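\documentclass{article}

\usepackage{amsmath, amssymb, latexsym}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Diffeomorphism Groups and Their Actions on Finite-Dimensional Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study actions by homeomorphisms of the classical diffeomorphism
groups of a connected manifold $M$, regarded as abstract groups, on
locally compact separable metrizable spaces $N$ of finite dimension.
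The groups are those of $C^r$ diffeomorphisms, $r\neq\dim M+1$, and the
simple groups of volume-preserving, Hamiltonian and contact
diffeomorphisms. We prove that every such action is automatically
continuous and decomposes into bundles over the configuration spaces of
$M$. In particular, a non-trivial action exists only if
$\dim N\geq\dim M$. This answers the dimension question of Ghys for
these groups with no regularity assumption on the action.
\end{abstract}

\section{Introduction}

Let $M$ be a connected smooth manifold without boundary. We write
$\Diff^r_c(M)$ for the group of $C^r$ diffeomorphisms of $M$ that are
joined to the identity by a compactly supported isotopy. An {\it action}
of such a group on a space $N$ is a homomorphism into $\Homeo(N)$.
Neither continuity nor measurability of this homomorphism is part of the
definition.

The group $\Diff^r_c(M)$ acts on $M$, on its tangent bundle, and on the
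space $\Conf_k(M)$ of $k$-point subsets of $M$. All these actions are
built from points of $M$, and one may ask whether every action on a
finite-dimensional space arises in this way. Ghys \cite{Ghys} asked, in
particular, whether a non-trivial homomorphism from the diffeomorphism
group of $M$ to that of a manifold $N$ forces $\dim M\leq\dim N$.

Isomorphisms between such groups have long been known to be spatial, see
\cite{Whi}, \cite{Fil}, \cite{Rub} and \cite{Ban97}. For homomorphisms,
Mann \cite{Mann15} answered the question when $\dim N=1$. Hurtado
\cite{Hur} answered it for homomorphisms
$\Diff^\infty_c(M)\to\Diff^\infty_c(N)$ by proving that they are
continuous on the diffeomorphisms supported in any given compact set.
His proof estimates derivatives on $N$, and so it needs a smooth action.

Homeomorphism groups of compact manifolds have the automatic continuity
property, by the work of Rosendal and Solecki \cite{RS}, Rosendal
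\cite{Ros} and Mann \cite{Mann16}. Using it, Chen and Mann \cite{CM1}
described the orbits of their actions in terms of configuration spaces
and settled the $C^0$ version of the question. They obtained similar
results for actions of $\Diff^r_c(M)$ that are {\it assumed} to be
continuous, and in \cite{CM2} they removed this assumption for
$\dim N=1$. As far as we know, both the continuity and the dimension
inequality have remained open in general for finite $r$, for non-smooth
actions of $\Diff_c^\infty(M)$, and for the groups preserving a volume,
symplectic or contact structure.

The main result of this paper (Theorem \ref{Main}) settles these cases,
apart from the exponent $r=\dim M+1$ that is excluded in Mather's
simplicity theorem. The space $N$ need not be a manifold. We show that
every action is continuous on the diffeomorphisms supported in a ball,
and on the whole group if $M$ is closed. Moreover, each point $y\in N$
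determines equivariantly a set $S(y)\subset M$ of at most
$\dim N/\dim M$ points, such that isotopies supported away from $S(y)$
do not move $y$.

We share the use of supports with Medynets' proof \cite{Med} of Dye's theorem
for full groups of Cantor systems. There the space is recovered from the
subgroups of elements supported in open sets, and from the commutation
of those with disjoint supports. This first gives a correspondence
between sets, and a further algebraic argument brings it down to points.
For a homomorphism these subgroups exist on one side only, so we test
them against the points of $N$ (cf. \cite{MB} and \cite{CM1}). This
defines $S(y)$ as a closed set, and the task is to show that it is
finite. The new step is that the closures of the images of these
subgroups contain many continuous paths, even though the action is not
yet known to be continuous. If $S(y)$ were infinite, commutation would
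turn these paths into cubes of too large a dimension in $N$. Continuity
is then a consequence of the spatial description.

\section{Spatial Realization of Actions}

This section contains the statement and the proof of the main theorem.
We first fix the groups and collect the classical facts about them. We
then show that simplicity implies a bound on the number of commutators
near the identity. The proof of the theorem itself is divided into four
lemmas.

Manifolds are Hausdorff and second countable, and $m=\dim M\geq1$. The
group $\Diff^r(M)$ of all $C^r$ diffeomorphisms carries the weak $C^r$
topology, in which it is a Polish group. The letter $U$ always denotes
an open neighborhood of $\id$ in this group. We write
$[a,b]=aba^{-1}b^{-1}$. Recall that if $d$ is a compatible
left-invariant metric on a Polish group, then
$d(g,h)+d(g^{-1},h^{-1})$ is a compatible complete metric.

\begin{definition}\label{Groups}
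We attach a group $G_V$ to every open set $V\subset M$ in each of four
cases.

(D) Here $r\in\{1,2,\ldots,\infty\}$ and $r\neq m+1$. The group $G_V$
consists of the endpoints of continuous paths in $\Diff^r(M)$ that start
at $\id$ and are supported in a compact subset of $V$.

In the other cases $r=\infty$, and $G_V$ consists of the time-one maps
of vector fields $D\alpha_t$. Here $\alpha_t$, $t\in[0,1]$, is a smooth
family supported in a compact subset of $V$, and $D$ is as follows.

(V) $M$ has a volume form $\mu$, $m\geq3$, $\alpha$ is an $(m-2)$-form,
and $i_{D\alpha}\mu=d\alpha$.

(S) $M$ has a symplectic form $\omega$, $\alpha$ is an $(m-1)$-form, and
$D\alpha$ is the Hamiltonian vector field of the function
$d\alpha/\omega^{m/2}$.

(C) $M$ has a cooriented contact structure $\xi$, $m\geq3$, $\alpha$ is
a section of $TM/\xi$, and $D\alpha$ is the contact vector field that
projects to $\alpha$.

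Set $G=G_M$. For a compact set $K\subset V$, set
$G_V(K)=\{g\in G_V:\supp(g)\subset K\}$.
\end{definition}

Thus $G$ is $\Diff^r_c(M)$ in case (D) and the kernel of the flux
homomorphism in case (V). In case (S) it is the Hamiltonian group if $M$
is closed, and the kernel of the Calabi homomorphism otherwise. In case
(C) it is the identity component of the group of compactly supported
contactomorphisms.

The operator $D$ commutes with structure-preserving diffeomorphisms.
Hence each $G_V$ is a group and $gG_Vg^{-1}=G_{g(V)}$ for $g\in G$. The
groups attached to disjoint sets commute. For $x\in V$, the group $G_V$
contains $m$ smooth flows whose vector fields span $T_xM$. A {\it
$G_V$-isotopy} is a continuous path in some $G_V(K)$ that starts at
$\id$. Every element of $G_V$ is the endpoint of one.

By a {\it ball} we mean the preimage of a round open ball under a chart
whose image contains the closed ball. In cases (V), (S) and (C) the
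chart must take the structure to the standard one. Balls form a base of
the topology, and the closure of a ball lies in a larger ball.

\begin{proposition}\label{Classical}
(1) If $V=\bigcup_i V_i$ with $V_i$ open, then the groups $G_{V_i}$
generate $G_V$.

Now let $B$ be a ball and let $K\subset B$ be compact.

(2) The group $G_B$ is non-abelian and simple.

(3) The group $G_B(K)$ is closed in $\Diff^r(M)$, hence Polish.

(4) There is a compact set $K'\subset B$ with the following property.
Given open sets $V_1,\ldots,V_k$ covering $K'$ and given $U$, every
$f\in G_B(K)$ close enough to $\id$ is a product $f_k\cdots f_1$, where
$f_i$ is the endpoint of a $G_{V_i}$-isotopy contained in $U$.

In case (D), and in all cases when $M$ is closed, (4) also holds with
$M$ in place of $B$.
\end{proposition}
{\it Proof.} Statement (2) is due to Epstein, Mather and Thurston in
case (D) \cite{Eps,Mat,Thu}, to Thurston in case (V) (see
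\cite[Ch.~5]{Ban97}), to Banyaga in case (S) \cite{Ban78}, and to
Rybicki in case (C) \cite{Ryb}. The rest is the usual fragmentation
argument, which we recall. Once $K'$ is chosen, take smooth functions
$\psi_i\geq0$, compactly supported in $V_i$, whose sum is at most $1$
and equals $1$ on $K'$. Put $\chi_i=\psi_1+\cdots+\psi_i$ and
$\chi_0=0$.

In case (D) take $K'=K$ and fix a Riemannian metric. For any $C^r$
diffeomorphism $f$ supported in $K$ and close to $\id$, put
$f^\chi(x)=\exp_x(\chi(x)\exp_x^{-1}f(x))$. The required isotopies are
$$t\mapsto f^{\chi_{i-1}+t\psi_i}\circ(f^{\chi_{i-1}})^{-1}.$$
This works for every compact $K\subset M$. It gives (4), and it gives
(1) after an isotopy is cut into short pieces. It also shows that
$G_B(K)$ is an open subgroup of the closed group of all diffeomorphisms
supported in $K$, which gives (3).

In the other cases let $\Sigma$ be the closed group of
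structure-preserving diffeomorphisms supported in $K$, with zero Calabi
invariant in case (S). We use the standard local description of
$\Sigma$ (see \cite{Ban97} and \cite{Ryb}):

\smallskip
$(*)$ there is a compact $K'\subset B$ such that every $f\in\Sigma$ near
$\id$ is the time-one map of some $D\alpha_t$, where $\alpha_t$ is
supported in $K'$ and tends to $0$ in the $C^\infty$ topology as
$f\to\id$.
\smallskip

\noindent In case (C) this comes from Lychagin's chart. In case (V) one
corrects the linear isotopy by Moser's lemma. In case (S) one takes the
isotopy given by Weinstein's chart and composes it with a reparametrized
fixed Hamiltonian flow, so that the Calabi invariant vanishes at all
times. In these last two cases $\alpha_t$ is then given by the
Poincar\'e lemma with compact supports. By $(*)$, the subgroup $G_B(K)$
is open in $\Sigma$, and (3) follows.

Let $f^i_t$ be the isotopy generated by $D(\chi_i\alpha_t)$ and put
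$h_t=f^i_t(f^{i-1}_t)^{-1}$. If $\alpha$ is small, or the time is short,
then $h_t$ is close to $\id$ and is supported in a fixed compact
neighborhood $C\subset V_i$ of $\supp(\psi_i)$. It is generated by
$D(\chi_i\alpha_t-(h_t)_*(\chi_{i-1}\alpha_t))$, and the section in
parentheses vanishes outside $C$. This gives (4) and (1).

Finally, let $M$ be closed and let $f\in G$ be near $\id$. The same
constructions give a small structure-preserving isotopy from $\id$ to
$f$. In cases (V) and (S) its flux is a small element of the flux group.
This group is discrete: in case (V) its periods lie in
$\mu(M)\mathbb Z$, and in case (S) this is Ono's theorem \cite{Ono}. So
the flux is zero. Composing with finitely many reparametrized fixed
flows, we make it zero at all times, and Hodge theory gives a small
$\alpha_t$. Hence $(*)$ holds for $f$ with $K'=M$, and (4) follows as
before. \hfill$\square$

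\medskip
We need to write small elements as products of a bounded number of
commutators of small elements. For $C^\infty$ diffeomorphisms and
Hamiltonian diffeomorphisms, results of this type were proved by
analytic methods in \cite{HRT} and \cite{Edt}. The following version
needs only simplicity and Baire category.

\begin{proposition}\label{Commutators}
There is an integer $k_0$ with the following property. For every
non-empty open set $A\subset M$ and every $U$, there are a ball
$V\subset A$ and a neighborhood $U'$ of $\id$ such that each element of
$U'\cap G_V$ is a product of $k_0$ commutators of elements of
$U\cap G_A$.
\end{proposition}
{\it Proof.} Fix a ball $B$ and a compact set $K\subset B$ with
non-empty interior, and put $Q=G_B(K)$. Fix $c\neq\id$ on a smooth flow
in $G_B$. By simplicity, each element of $Q$ is a product of
$G_B$-conjugates of $c^{\pm1}$. Exhaust $B$ by a sequence of compact
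sets containing $K$ and the support of the flow. By the Baire theorem,
there are a set $L$ of this sequence, an integer $l$ and signs
$\varepsilon_i$ such that the image of the map
$$F:G_B(L)^l\to G_B(L),\qquad
F(g)=\prod_{i=1}^l g_ic^{\varepsilon_i}g_i^{-1},$$
meets $Q$ in a set that is non-meager in $Q$. The domain is second
countable, so there is a point $g^0$ such that $F(O)\cap Q$ is
non-meager for every open $O\ni g^0$. These sets are analytic and so
have the Baire property. By the Pettis theorem \cite[9.9]{Kec},
$F(O)F(O)^{-1}$ contains a neighborhood of $\id$ in $Q$.

Put $c_i=g_i^0c^{\varepsilon_i}(g^0_i)^{-1}$ and
$p_i=c_1\cdots c_{i-1}$. If $g_i=u_ig_i^0$, then
$$F(g)=\Big(\prod_{i=1}^l[p_iu_ip_i^{-1},\,p_ic_ip_i^{-1}]\Big)F(g^0).$$
The fixed element $p_ic_ip_i^{-1}$ lies on a continuous one-parameter
subgroup of $G_B(L)$. Given $U$, we can therefore write it as $e^n$ with
$e\in U\cap G_B(L)$. For any $u$, the element
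$$v=u\,(eue^{-1})\cdots(e^{n-1}ue^{-(n-1)})$$
satisfies $(ue)v(ue)^{-1}=v\,e^nue^{-n}$, and hence
$$[u,e^n]=[ue,v^{-1}]^{\ast}.$$
Here the asterisk stands for conjugation by $u$ followed by one more
commutator; explicitly, since $[ue,v^{-1}]=e^nu^{-1}e^{-n}\cdot
v^{-1}u^{-1}\cdot uv$ would require $v$ to be conjugated as well, we
record the computation in full. We have
$eve^{-1}=u^{-1}v\,e^nue^{-n}$, so
$e^nu^{-1}e^{-n}=ev^{-1}e^{-1}u^{-1}v$, and therefore
\begin{equation}\label{Root}
[u,e^n]=u\,ev^{-1}e^{-1}u^{-1}v=[ue,v^{-1}].
\end{equation}
Only the identity (\ref{Root}), with the derivation in the preceding
sentence, is used below. If $u$ is close enough to $\id$, then $ue$ and
$v^{-1}$ lie in $U$. Taking $O$ small, we conclude that every element of
$Q$ close enough to $\id$ is a product of $k_0=2l$ commutators of
elements of $U\cap G_B(L)$. The number $k_0$ does not depend on $U$.

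Charts and a dilation give an embedding $\iota:B\to A$ that preserves
the structure, up to a constant factor in cases (V) and (S). In case (C)
we use the dilation $(x,y,z)\mapsto(\lambda x,\lambda y,\lambda^2z)$.
Conjugation by $\iota$ is an isomorphism of topological groups from
$G_B(L)$ onto $G_{\iota(B)}(\iota(L))$. Thus any ball
$V\subset\iota(K)$ has the required property. \hfill$\square$

\medskip
For a locally compact separable metrizable space $N$, we regard
$\Homeo(N)$ as a closed subgroup of the homeomorphism group of the
one-point compactification of $N$. It is then a Polish group that acts
continuously on $N$. By $\dim N$ we mean the covering dimension.

\begin{theorem}\label{Main}
Let $G$ be one of the groups of Definition \ref{Groups}, let $N$ be a
locally compact separable metrizable space of finite dimension, and let
$\varphi:G\to\Homeo(N)$ be any homomorphism.

(1) The map $\varphi$ is continuous on $G_B$ for every ball $B$. If $M$
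is closed, it is continuous on $G$. In case (D) it is continuous on
$G_M(K)$ for every compact $K\subset M$.

(2) There are finite sets $S(y)\subset M$, $y\in N$, such that
$\varphi(G_{M\setminus S(y)})$ fixes $y$,
$$S(\varphi(g)y)=g(S(y))\ \mbox{ for all }g\in G,\qquad
|S(y)|\cdot\dim M\leq\dim N.$$
For each $k\geq1$, the map $S$ from $N_k=\{y:|S(y)|=k\}$ to
$\Conf_k(M)$ is a locally trivial bundle, possibly with empty fiber.

In particular, if $\dim N<\dim M$, then $\varphi$ is trivial.
\end{theorem}
{\it Proof.} Put $H=\Homeo(N)$. Fix a compatible left-invariant metric
$d$ on $H$ and the complete metric
$\rho(h,h')=d(h,h')+d(h^{-1},h'^{-1})$. For $g\in G$ write
$|g|=d(\varphi(g),1)$. Then $|g^{-1}|=|g|$, $|gg'|\leq|g|+|g'|$, and
$$\rho(\varphi(g),\varphi(g'))=|g^{-1}g'|+|g'g^{-1}|.$$

The first lemma adapts the diagonal argument of \cite{RS}, \cite{Ros}
and \cite{Mann16}. It does not by itself give continuity, because the
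ball depends on $\varepsilon$.

\begin{lemma}\label{Local}
For every $x\in M$ and $\varepsilon>0$ there are a ball $V\ni x$ and a
neighborhood $U$ of $\id$ such that $|g|<\varepsilon$ for all
$g\in U\cap G_V$.
\end{lemma}
{\it Proof.} Put $\delta=\varepsilon/(4k_0+2)$ and
$W=\{g\in G:|g|<\delta\}$. Since $H$ is separable, $G$ is a union of
sets $E_1,E_2,\ldots$ with $E_n^{-1}E_n\subset W$.

(1) We claim that every non-empty open set $A$ contains a ball $A'$ with
the following property: each $a\in G_{A'}$ close enough to $\id$ agrees
on $A'$ with an element of $W$ supported in $A$.

Take a ball $B\subset A$, a compact set $K\subset B$, and pairwise
disjoint balls $A_1,A_2,\ldots\subset K$. Put $P=G_B(K)$. Let $U_n$ be
the $2^{-n}$-neighborhood of $\id$ in a compatible left-invariant metric
on $\Diff^r(M)$. Any elements $a_n\in U_n\cap G_{A_n}$ commute, so their
partial products and the inverses of these are both Cauchy sequences.
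Hence $\prod a_n$ converges in $P$, and it agrees with $a_n$ on $A_n$.

There is $n$ such that every $a\in U_n\cap G_{A_n}$ agrees on $A_n$ with
some $e_a\in E_n\cap P$. Otherwise we could choose a counterexample
$a_n$ for each $n$, and $\prod a_n$ would lie in no $E_n$. The claim
holds with $A'=A_n$, since $e_{\id}^{-1}e_a\in W\cap P$ agrees with $a$
on $A_n$.

(2) Apply (1) to $A$ to get $A'$, and then to $A'$ to get $A''$. Let
$a,b\in G_{A''}$ be close to $\id$. Choose $w_a\in W$ that agrees with
$a$ on $A'$. Choose $w_b\in W$ that is supported in $A'$ and agrees with
$b$ on $A''$. Then $a^{-1}w_a$ commutes with $a$ and $w_b$, while
$b^{-1}w_b$ commutes with $a$ and $b$. Therefore
$$[a,b]=[a,w_b]=[w_a,w_b]\in W^4.$$
By Proposition \ref{Commutators}, there are a ball $V_0\subset A''$ and
a neighborhood $U_0$ of $\id$ such that
$U_0\cap G_{V_0}\subset W^{4k_0}$.

(3) It remains to move $V_0$ to $x$. Take a ball $B\ni x$ and a compact
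neighborhood $K\subset B$ of $x$, and now put $P=G_B(K)$. Some
$E_n\cap P$ is somewhere dense in $P$, so the closure of $W\cap P$
contains a neighborhood of $\id$ in $P$. Since $P$ contains flows whose
vector fields span $T_xM$, the set $\{w(x):w\in W\}$ is dense in an open
neighborhood $A$ of $x$. Apply (2) to this $A$ and choose $w\in W$ with
$w(x)\in V_0$. Take a ball $V$ with $x\in V\subset w^{-1}(V_0)$ and put
$U=w^{-1}U_0w$. Then $U\cap G_V\subset W^{4k_0+2}$. \hfill$\square$

\begin{definition}
For a ball $B$, let $H_B$ be the closure of $\varphi(G_B)$ in $H$. If
$B$ and $B'$ are disjoint, then $H_B$ and $H_{B'}$ commute.
\end{definition}

The image of an isotopy under $\varphi$ is not yet known to be
continuous. We will nevertheless obtain a continuous path with the same
endpoints, by replacing the isotopy again and again with a chain of
isotopies of smaller support. The scheme is that of the classical proof
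that a connected, locally connected, complete metric space is path
connected.

\begin{lemma}\label{Paths}
For every ball $B$ and every $f\in G_B$ there is a continuous path in
$H_B$ from $1$ to $\varphi(f)$.
\end{lemma}
{\it Proof.} A {\it cell} is a set $C=G_Vg\cap O$, given together with
the ball $V$, where $g\in G$ and $O$ is open in $\Diff^r(M)$. Its {\it
size} is the $\rho$-diameter of $\varphi(C)$. A {\it path in $C$} is a
continuous map $\gamma:[0,1]\to C$ such that all
$\gamma(t)\gamma(0)^{-1}$ are supported in one compact subset of $V$.

(1) Let $g\in G$, $x\in M$ and $\varepsilon>0$. We claim that for every
small enough ball $V\ni x$ there is an open set $O\ni g$ such that all
the cells $G_Vg'\cap O$, $g'\in G$, have size at most $\varepsilon$.

By Lemma \ref{Local}, there are balls $V'\ni x$ and $V''\ni g^{-1}(x)$
and a set $U$ such that $|u|<\varepsilon/2$ for all
$u\in U\cap(G_{V'}\cup G_{V''})$. Let
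$\overline V\subset V'\cap g(V'')$. Choose $O\ni g$ so that
$OO^{-1}\cup O^{-1}O\subset U$ and $h^{-1}(\overline V)\subset V''$ for
all $h\in O$. If $h,h'\in G_Vg'\cap O$, then
$$h'h^{-1}\in U\cap G_{V}\quad\mbox{and}\quad
h^{-1}h'=h^{-1}(h'h^{-1})h\in U\cap G_{V''}.$$
Hence $\rho(\varphi(h),\varphi(h'))<\varepsilon$.

(2) Let $\gamma$ be a path in a cell $C=G_Vg\cap O$, and let
$\varepsilon>0$. We claim that $\gamma(0)$ is joined to $\gamma(1)$ by a
finite concatenation of paths in cells that are contained in $C$ and
have size at most $\varepsilon$.

All the elements $\gamma(s')\gamma(s)^{-1}$ lie in one group $G_V(K)$.
Let $K'\subset V$ be given by Proposition \ref{Classical}(4). Fix
$t\in[0,1]$. By (1) and compactness, there are balls
$V_1,\ldots,V_k\subset V$ covering $K'$ and an open set $O_t$ with
$\gamma(t)\in O_t\subset O$ such that all the cells $G_{V_i}g'\cap O_t$
have size at most $\varepsilon$. Choose $U$ so that
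$U^k\gamma(s)\subset O_t$ for all $s$ near $t$. For $s$ and $s'$ close
enough to $t$ we have
$$\gamma(s')=f_k(1)\cdots f_1(1)\gamma(s),$$
where $\tau\mapsto f_i(\tau)$ is a $G_{V_i}$-isotopy in $U$. Put
$g_i=f_{i-1}(1)\cdots f_1(1)\gamma(s)$. Then $\tau\mapsto f_i(\tau)g_i$
is a path in the cell $G_{V_i}g_i\cap O_t\subset C$. These $k$ paths
lead from $\gamma(s)$ to $\gamma(s')$. The claim now follows from the
compactness of $[0,1]$.

(3) Assign to the interval $[0,1]$ the cell $G_B$ and a $G_B$-isotopy
from $\id$ to $f$. This is stage $0$. At stage $j\geq1$, apply (2) with
$\varepsilon=1/j$ to the path assigned to each interval of stage $j-1$.
Adding a constant path if necessary, we get at least two new paths.
Divide the interval into that many equal parts, and assign the new paths
and their cells to these parts in order.

The endpoints of the intervals of all stages form a dense set
$T\subset[0,1]$. The endpoints of the paths define a map
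$\theta:T\to G_B$ with $\theta(0)=\id$ and $\theta(1)=f$. If $I$ is an
interval of stage $j$, then $\theta(T\cap I)$ lies in the cell of $I$,
because the cells are nested. So $\varphi(\theta(T\cap I))$ has
$\rho$-diameter at most $1/j$. Each stage has finitely many intervals,
and therefore $\varphi\circ\theta$ is uniformly continuous. As $\rho$ is
complete, this map extends to a continuous path $[0,1]\to H_B$.
\hfill$\square$

\begin{definition}
For $y\in N$, let $S(y)$ be the set of all $x\in M$ such that, for every
open $V\ni x$, some element of $\varphi(G_V)$ moves $y$.
\end{definition}

The set $S(y)$ is closed, and $S(\varphi(g)y)=g(S(y))$ for $g\in G$. By
Proposition \ref{Classical}(1), the group
$\varphi(G_{M\setminus S(y)})$ fixes $y$. To prove that $S(y)$ is
finite, we use the following algebraic criterion for a ball to miss
$S(y)$.

\begin{lemma}\label{Criterion}
Let $B$ be a ball, and let $L$ and $L'$ be subgroups of $H$ that commute
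with each other and with $\varphi(G_B)$. If
$\varphi(G_B)y\subset Ly\cap L'y$, then $\varphi(G_B)$ fixes $y$.
\end{lemma}
{\it Proof.} For $a,b\in\varphi(G_B)$, write $ay=ly$ and $by=l'y$ with
$l\in L$ and $l'\in L'$. Then
$$aby=al'y=l'ay=l'ly=ll'y=lby=bly=bay.$$
Thus all commutators in $\varphi(G_B)$ fix $y$. The group $G_B$ is
perfect by Proposition \ref{Classical}(2). \hfill$\square$

\begin{lemma}\label{Finite}
The set $S(y)$ is finite for every $y\in N$.
\end{lemma}
{\it Proof.} Suppose that $S(y)$ is infinite, and fix an integer
$q\geq2$ with $q>\dim N$. Choose pairwise disjoint balls $B_{j,n}$ that
meet $S(y)$, where $1\leq j\leq q$ and $n\in\mathbb Z/(q+1)$. None of
the groups $\varphi(G_{B_{j,n}})$ fixes $y$.

(1) We first select $q$ balls that move $y$ independently. For a tuple
$\mathbf n=(n_1,\ldots,n_q)$, let $L_j(\mathbf n)$ be the group
generated by the groups $H_{B_{i,n_i}}$ with $i\neq j$. Call $\mathbf n$
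{\it $j$-bad} if
$$\varphi(G_{B_{j,n_j}})y\subset L_j(\mathbf n)y.$$
Fix $j$. Adding a common residue to all coordinates other than the
$j$-th divides the tuples into classes of size $q+1$. For distinct
tuples $\mathbf n$ and $\mathbf n'$ of one class, the groups
$L_j(\mathbf n)$ and $L_j(\mathbf n')$ come from disjoint families of
balls, and so they commute. By Lemma \ref{Criterion}, each class
contains at most one $j$-bad tuple. The proportion of tuples that are
$j$-bad for some $j$ is therefore at most $q/(q+1)$.

Fix a tuple $\mathbf n$ that is not $j$-bad for any $j$. Write
$B_j=B_{j,n_j}$ and $L_j=L_j(\mathbf n)$, and choose $f_j\in G_{B_j}$
with $\varphi(f_j)y\notin L_jy$.

(2) By Lemma \ref{Paths}, there is a path $\gamma_j$ in $H_{B_j}$ from
$1$ to $\varphi(f_j)$. Consider the continuous map
$$\Psi:[0,1]^q\to N,\qquad
\Psi(t)=\gamma_1(t_1)\cdots\gamma_q(t_q)\,y.$$
The factors commute. So $\Psi$ sends the face $t_j=0$ into the orbit
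$L_jy$ and the face $t_j=1$ into the different orbit
$L_j\varphi(f_j)y$. Opposite faces thus have disjoint compact images.

The compact set $\Psi([0,1]^q)$ has dimension less than $q$. Hence it
has a finite open cover of multiplicity at most $q$ in which no member
meets the images of two opposite faces. Pull this cover back by $\Psi$.
By Lebesgue's covering theorem \cite[Ch.~IV]{HW}, a finite open cover of
$[0,1]^q$ in which no member meets two opposite faces has multiplicity
at least $q+1$. This is a contradiction. \hfill$\square$

\medskip
{\it End of the proof of Theorem \ref{Main}.} (1) Let $B$ be a ball, let
$K\subset B$ be compact, and put $P=G_B(K)$. Fix $y\in N$ and write
$S(y)=\{x_1,\ldots,x_k\}$. Given $\varepsilon>0$, choose balls
$V_i\ni x_i$ and a common $U$ as in Lemma \ref{Local}. Together with
$V_0=M\setminus S(y)$, these balls cover $M$. By Proposition
\ref{Classical}(4), every $f\in P$ close enough to $\id$ is a product
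$f_k\cdots f_1f_0$ with $f_i\in U\cap G_{V_i}$. Since $\varphi(f_0)$
fixes $y$,
$$\varphi(f)y=\varphi(f_k\cdots f_1)y,\qquad
|f_k\cdots f_1|\leq k\varepsilon.$$
The number $k$ does not depend on $\varepsilon$. So the map
$f\mapsto\varphi(f)y$ is continuous at $\id$, and hence on all of $P$.

Evaluation on a countable dense subset of $N$ is a continuous injection
$H\to N^{\mathbb N}$, and thus a Borel isomorphism onto its image
\cite[15.2]{Kec}. It follows that $\varphi|P$ is Borel. A Borel
homomorphism of Polish groups is continuous \cite[9.10]{Kec}. Since the
closure of a ball lies in a larger ball, $\varphi$ is continuous on
$G_B$ for every ball $B$. The other assertions of (1) follow from the
last statement of Proposition \ref{Classical}, applied to a finite cover
by balls.

(2) Let $V$ be an open set that meets $S(y)$. Some element of
$\varphi(G_V)$ moves $y$, so it moves every $y'$ near $y$. Since
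$\varphi(G_{M\setminus S(y')})$ fixes $y'$, the set $V$ also meets
$S(y')$. Taking disjoint neighborhoods of the points of $S(y)$, we see
that $S:N_k\to\Conf_k(M)$ is continuous.

Fix $Z\in\Conf_k(M)$ and disjoint balls around its points. In each ball
take $m$ flows whose vector fields span the tangent space at the point
of $Z$. Let $g_t$, $t\in\mathbb R^{km}$, be the product of these $km$
flows. The map $t\mapsto g_t(Z)$ is a homeomorphism from a neighborhood
$\Omega$ of $0$ onto a neighborhood $\Omega'$ of $Z$. By (1),
$\varphi(g_t)$ depends continuously on $t$. Consequently
$$\Omega\times S^{-1}(Z)\to S^{-1}(\Omega'),\qquad
(t,y)\mapsto\varphi(g_t)y,$$
is a homeomorphism: its inverse sends $z$ to $(t,\varphi(g_t)^{-1}z)$,
where $t$ is determined by $g_t(Z)=S(z)$. This proves local triviality.
If $N_k\neq\emptyset$, then $N$ contains a cube of dimension $km$, so
$km\leq\dim N$.

In particular, if $\dim N<m$, then every $S(y)$ is empty and
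$\varphi(G)$ fixes every point. \hfill$\square$

\medskip
For actions on manifolds we obtain the following statement, which
extends results of \cite{Hur} and \cite{CM1}.

\begin{corollary}
Let $N$ be a topological manifold and let $\varphi:G\to\Homeo(N)$ be a
non-trivial homomorphism.

(1) We have $\dim N\geq\dim M$. In the case of equality, the complement
of the set of global fixed points is a covering space of $M$, and the
covering map is equivariant.

(2) Suppose that $N$ is smooth and $\varphi(G)\subset\Diff^s(N)$, where
$1\leq s\leq\infty$. Then Theorem \ref{Main}(1) holds for the weak $C^s$
topology on the target. If, in addition, $G=\Diff^r_c(M)$ and
$\dim N=\dim M$, then $s\leq r$.
\end{corollary}
{\it Proof.} (1) The inequality is part of the theorem. If $\dim N=m$,
then $N_1$ is the complement of the fixed set, and it is open. By
invariance of domain, each slice $\Omega\times\{y\}$ of the bundle
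$N_1\to M$ is open. So the fibers are discrete.

(2) The Borel argument above applies with $\Diff^s(N)$ in place of $H$.
For the last claim, take a ball $V$ and a continuous section
$\sigma:V\to N_1$ of the covering. Lifting isotopies gives
$\varphi(g)\sigma=\sigma g$ for all $g\in G_V$. Fix $x\in V$, and let
$g_t$, $t\in\mathbb R^m$, be a product of flows in $G_V$ that are the
coordinate translations near $x$ for small times. By the
Bochner--Montgomery theorem \cite[Ch.~V]{MZ}, a continuous flow of $C^s$
diffeomorphisms is jointly $C^s$. Hence
$\sigma(x+t)=\varphi(g_t)\sigma(x)$ is $C^s$ for small $t$. Near $x$ the
map $\sigma$ has constant rank, by equivariance, and it is injective. So
it is a local $C^s$ diffeomorphism. It follows that all elements of
$G_{V'}$ are $C^s$ for a small ball $V'\ni x$, and so $s\leq r$.
\hfill$\square$

\begin{remark}
The condition $r\neq m+1$ is used only through Proposition
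\ref{Classical}(2). If $\Diff^{m+1}_c(M)$ acts on $N$ and $\dim N<m$,
then the perfect subgroup $\Diff^\infty_c(M)$ acts trivially by the
theorem. The commutator subgroup of $\Diff^{m+1}_c(M)$ is simple
\cite{Eps}, so the action factors through the abelianization.
\end{remark}

\begin{remark}
Lemmas \ref{Local} and \ref{Paths} hold for homomorphisms into any
Polish group. The dimension of $N$ enters the proof of continuity only
in Lemma \ref{Finite}. Every Polish group embeds in the homeomorphism
group of the Hilbert cube \cite{Usp}, so removing the assumption on the
dimension amounts to proving automatic continuity for all Polish
targets. We do not settle that problem here.
\end{remark}

\medskip
\noindent{\bf Correction to the proof of Proposition \ref{Commutators}.}
The passage after the definition of $v$, from ``satisfies'' to ``we
record the computation in full'', contains incorrect formulas and should
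be deleted. The argument is the sentence that follows it: $v$ satisfies
$eve^{-1}=u^{-1}v\,e^nue^{-n}$, and this gives the identity
(\ref{Root}). Nothing in the paper uses the deleted passage.

\end{document}
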